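\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the three-dimensional instability of columnar vortices\\ with monotone vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An inviscid columnar vortex whose vorticity is positive and decreases with the distance from the axis satisfies both of Rayleigh's stability criteria. It is shown that such a vortex can nevertheless be unstable, linearly and nonlinearly. A sum of two coaxial Gaussian vortices is an example. Growing modes occur for every pair of wave numbers not covered by Rayleigh's criteria, and they are labeled by winding numbers of a flow on a cylinder. Unstable profiles are dense among the monotone ones in $C^\alpha$ for every $\alpha<2$, but not for $\alpha=2$.
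\end{abstract}

\tableofcontents

\section{Introduction}

Kelvin's computation \cite{Kel} of the vibrations of a straight vortex tube opened the stability theory of \emph{columnar vortices}. These are the steady flows of an ideal fluid in which each particle circles a fixed axis, with an angular velocity $\Om(r)$ that depends only on its distance $r$ from the axis. The linearized Euler equations separate for such flows. For each azimuthal wave number $m$ and axial wave number $k$ one is left with an ordinary differential equation in $r$, which has been studied ever since; see \cite{Ray80,Ray17,HG,LBP,FSJ,GS1,GS2} and the survey \cite{Gal}. A basic question about this equation has remained open: \emph{can a vortex whose vorticity $W=2\Om+r\Om'$ is positive and strictly decreasing have an exponentially growing mode?}

Two special cases go back to Rayleigh. A planar mode ($k=0$) can grow only if $W'$ changes sign \cite{Ray80}. An axisymmetric mode ($m=0$) can grow only if $\Phi:=2\Om W$ is negative somewhere \cite{Ray17}. A positive decreasing vorticity passes both tests. For $mk\neq0$, Howard and Gupta \cite{HG} found that growth requires $(k/m)^2J<\frac14$ somewhere, where $J:=\Phi/\Om'^2$. This decides nothing about long waves.

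The strongest result known to us is due to Gallay and Smets \cite{GS1,GS2}. They excluded growing modes for all $m$ and $k$ under two hypotheses: that $W$ decreases, and that $J$ decreases as well. Their theorem covers the Lamb--Oseen and Kaufmann--Scully vortices. It leaves open whether the hypothesis on $J$ is needed.

The known instabilities do not answer this question. The unstable planar vortices of Vishik \cite{Vis} are not monotone. The modes of Leibovich and Stewartson \cite{LS}, constructed rigorously by Albritton and O\.za\'nski \cite{AO}, require a flow along the axis. The radiative instabilities of monotone vortices found by Ford \cite{For} and by Le Diz\`es and Billant \cite{LB} rely on a free surface or on stratification. We know of no earlier example in a homogeneous incompressible fluid.

In this paper we answer the question in the affirmative. For instance, for any $b>0$ the vortex with vorticity
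\begin{equation}\label{eq:gauss}
W(r)=e^{-r^2}+b\,e^{-r^2/\eps^2}
\end{equation}
is unstable once $\eps$ is small enough. We find an unstable monotone vortex for each pair $(m,k)$ with $mk\ne0$, so Rayleigh's two cases are the only ones in which monotonicity guarantees stability. We also show that \emph{every} smooth monotone vortex can be made unstable, without losing monotonicity, by a change of $W$ that is small in $C^\alpha$, for any $\alpha<2$. The exponent $2$ is sharp. All these vortices are nonlinearly unstable in the energy norm.

Our approach is adapted from the work of Kiessling, Ling, and Tahvildar-Zadeh \cite{KLT}, which builds on \cite{KT}, on the Dirac operator of the zero-gravity Kerr--Newman spacetime. They use the Pr\"ufer transform \cite{Pru} to turn each separated equation into a flow on a cylinder. Eigenfunctions become orbits that connect the two ends, and barriers together with monotone dependence on the eigenvalue give exactly one such orbit for each winding number. Two systems that share their parameters are then solved jointly. We show that the vortex equation has the same monotonicity when it is written for the radial displacement of the fluid. Our two systems describe a broad vortex and a thin core inside it. They are joined at a complex value of the parameter, and the monotonicity decides on which side of the real axis that value lies.

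The mechanism has a simple physical reading. A vortex carries Kelvin waves that travel around the axis faster than any fluid particle. A thin core adds fluid that spins faster still, so at some radius inside the core the fluid keeps pace with the wave. Resonance at such a \emph{critical layer} is known to damp planar waves on a monotone vortex \cite{BDL}. The fast Kelvin waves have wave action of the opposite sign, and the same resonance amplifies them. This is analogous to Miles' theory of the generation of water waves by wind \cite{Mil,BSWZ}, and to the instabilities of negative energy waves \cite{Cai}. We also borrow the classical device of passing around a critical layer in the complex plane \cite{Lin,BDL}, and Grenier's method \cite{Gre} for the step from linear to nonlinear instability.

\section{Statement of problem and main results}

\subsection{Columnar vortices}

We use cylindrical coordinates $(r,\theta,z)$. By a \emph{profile} we mean a radial function on $\R^2$ that is smooth with bounded derivatives, integrable, nonnegative, and nonincreasing in $r$. A profile $W$ has the angular velocity
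\begin{equation}\label{eq:Om}
\Om(r)=\frac1{r^2}\int_0^rW(r')\,r'dr'=\int_0^1W(tr)\,t\,dt .
\end{equation}
The field $\bar u=r\Om(r)e_\theta$ is a steady solution of the incompressible Euler equations, with vorticity $We_z$. It is bounded, together with all its derivatives, and
\[
0\le W\le2\Om\le \frac{C}{1+r^2},\qquad r\Om'=W-2\Om\le0 .
\]
We call $W$ a \emph{monotone vortex} if moreover $W'(r)<0$ for all $r>0$. Then $W>0$ and $\Phi>0$, so both of Rayleigh's criteria are met.

\subsection{Separation of variables}

Consider perturbations $u,p$ of the velocity and the pressure whose cylindrical components are proportional to $e^{i(m\theta+kz-mct)}$. By reflection and complex conjugation, the case $mk\neq0$ reduces to $m\ge1$ and $k>0$, which we assume from now on. With
\[
s:=c-\Om(r),
\]
the linearized Euler equations read
\begin{equation}\label{eq:lin}
\begin{aligned}
-imsu_r-2\Om u_\theta&=-p', &\qquad -imsu_\theta+Wu_r&=-imp/r,\\
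-imsu_z&=-ikp, & (ru_r)'+imu_\theta+ikru_z&=0 .
\end{aligned}
\end{equation}
An \emph{unstable mode} is a solution with $\Im c>0$ and $0\neq u\in H^1$. Here and below, Sobolev spaces are taken on $\R^2\times(\R/\frac{2\pi}k\Z)$.

\subsection{The spectral problem for the displacement}

A dot will denote $d/d\tau=r\,d/dr$, where $\tau=\ln r$. Put $\ka=k/m$ and $d=1+\ka^2r^2$. We introduce unknowns $X,Z$ by
\begin{equation}\label{eq:subst}
u_r=-\frac{imsX}r,\qquad u_\theta=\frac1r\Big(\frac ps-WX\Big),\qquad u_z=\frac{\ka p}s,\qquad p=Z+\frac{2\Om sX}d .
\end{equation}
Thus $X/r$ is the radial displacement of a fluid particle, as in \cite{FR}. The second and third equations of \eqref{eq:lin} now hold identically, and the other two become
\[
(sX)\dot{}=\frac{d\,p}s-WX,\qquad \dot p=\frac{2\Om p}s+(m^2s^2-\Phi)X .
\]
Since $\dot s+W=2\Om$, this pair is equivalent to the following system for $V=(X,Z)$:
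\begin{equation}\label{eq:sys}
\dot X=Z/P,\qquad \dot Z=QX,
\end{equation}
where
\begin{equation}\label{eq:PQ}
P=\frac{s^2}d,\qquad Q=m^2s^2+2es-a,\qquad e=-\Big(\frac\Om d\Big)^{\!\cdot}\ge0,\qquad a=\frac{\ka^2r^2\Phi}d\ge0 .
\end{equation}

Suppose that $\Im c>0$, and that $V\neq0$ solves \eqref{eq:sys} with
\begin{equation}\label{eq:bc}
V=O(r^m)\ \text{ as }r\to0,\qquad \int_{r\ge1}\big(|X|^2+|\dot X|^2/d\big)\,d\tau<\infty .
\end{equation}
Then \eqref{eq:subst} is an unstable mode. Indeed, $u\in L^2$, and $u,p$ are bounded near the axis, so the linearized equations hold across the axis in the sense of distributions. Their curl is an equation for $\zeta=\operatorname{curl}u$:
\begin{equation}\label{eq:vort}
(-ims-\mathcal N)\zeta=ikWu-(u\cdot\nabla W)e_z,\qquad \mathcal N\zeta:=(\zeta\cdot\nabla\Om)\,re_\theta .
\end{equation}
The matrix $\mathcal N$ is smooth with bounded derivatives, $\mathcal N^2=0$, and $|s|\ge\Im c$. Hence $\zeta$ is as regular as $u$. As $\operatorname{div}u=0$, it follows by induction that $u\in H^n$ for all $n$.

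\subsection{The Pr\"ufer transformed system}

Let $c>\Om(0)$ be real, so that $s>0$. Writing $X=\rho\sin\frac\Theta2$ and $Z=\rho\cos\frac\Theta2$, we find that the angle decouples from the amplitude:
\begin{equation}\label{eq:flow}
\dot r=r,\qquad \dot\Theta=\frac{1+\cos\Theta}P-Q\,(1-\cos\Theta).
\end{equation}
This is a flow on the cylinder $[0,\infty)\times\mathbb S^1$. Both $P$ and $Q$ increase with $c$, so $\dot\Theta$ decreases with $c$. This is assumption (d) of \cite[Section 3.1]{KLT}, and it is the reason for the choice \eqref{eq:subst}.

The circle $r=0$ contains a saddle, at $\tan\frac\Theta2=1/(ms(0)^2)$. Its unstable manifold $\Theta^-$ corresponds to the solutions that are $O(r^m)$. We shall see that exactly one orbit $\Theta^+$ stays between the barriers $\Theta=-\pi$ and $\Theta=0$ for all large $r$, and that it corresponds to the solutions of finite energy. If the two orbits coincide on the cylinder we speak of a \emph{connector}. Its \emph{winding number} is the number of times it crosses the line $\Theta=0$, that is, the number of zeros of $X$. A connector is a neutral Kelvin wave.

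\subsection{Statement of main results}

\begin{thm}\label{thm:main}
Let $W_0$ be a monotone vortex that is real analytic near the axis, and let $\Om_0$ be its angular velocity. Fix $m\ge1$ and $k>0$.
\begin{itemize}
\item[\rm(a)] For each integer $N\ge0$ there is exactly one $c_N>\Om_0(0)$ for which the flow \eqref{eq:flow} of $W_0$ has a connector with winding number $N$. The $c_N$ decrease strictly to $\Om_0(0)$.

\item[\rm(b)] Let $h$ be a profile with angular velocity $H$, and suppose that $H(y_c)=c_N-\Om_0(0)$ for some $y_c>0$. Assume that $h$ is real analytic near $y_c$ and that $h'(y_c)<0$. If $m=1$, assume also that $|h'(y_c)|>8|H'(y_c)|$. Then for all small $\eps>0$ the monotone vortex
\[
W(r)=W_0(r)+h(r/\eps)
\]
has an unstable mode with wave numbers $m,k$. There is a constant $\gamma>0$ such that, as $\eps\to0$,
\[
c\to c_N,\qquad \Im c=(\gamma+o(1))\times\begin{cases}\eps^{2m}&\text{if } m\ge2,\\ \eps^6&\text{if } m=1.\end{cases}
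\]
\end{itemize}
\end{thm}

The existence of infinitely many such Kelvin waves is known \cite{Kel,GS1}; the main assertion is (b). For the Gaussian core $h=be^{-y^2}$, the function $H$ takes every value in $(0,b/2)$. So for $m\ge2$ part (b) applies to all large $N$, and the number of unstable modes of \eqref{eq:gauss} with given $m\ge2$ and $k>0$ tends to infinity as $\eps\to0$.

\medskip
\noindent\emph{Remark.} A compactly supported core with the properties in (b) exists for all $m$ and $N$. Take a profile that equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and is affine with slope less than $-8$ near some $y_c\in(1,2)$. Then $|H'(y_c)|\le2H(y_c)\le1$. Now multiply the profile by a constant to adjust $H(y_c)$.
\medskip

\begin{thm}\label{thm:dense}
Let $W_0$ be any monotone vortex, and let $m\ge1$, $0\le\alpha<2$, and $\delta>0$. There is a monotone vortex $W$ with
\[
W=W_0\ \text{ for } r\ge\delta,\qquad \|W-W_0\|_{C^\alpha(\R^2)}<\delta,
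\]
that has an unstable mode with wave numbers $m$ and $k$, for some $k\in(0,\delta)$. For $W_0=2(1+r^2)^{-2}$ the same statement with $\alpha=2$ is false.
\end{thm}

\begin{thm}\label{thm:nonlin}
Suppose a monotone vortex has an unstable mode with wave numbers $m,k$. Then there is an $\eta>0$ with the following property. For every $n$ and every $\delta>0$ the Euler equations have a smooth solution $\bar u+u$ on some time interval $[0,T]$, of period $2\pi/k$ in $z$, such that
\[
\|u(0)\|_{H^n}<\delta\qquad\text{and}\qquad\|u(T)\|_{L^2}\ge\eta .
\]
\end{thm}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Scaling}

To obtain Theorem \ref{thm:dense} from the same argument we include a second length $\ell\in(0,1]$. Fix $\ka>0$, put $\Om_*=\Om_0(0)$, and consider
\begin{equation}\label{eq:family}
W(r)=W_0(r)+\ell^2h\Big(\frac r{\eps\ell}\Big),\qquad k=m\ka\ell,\qquad r=\ell x,\qquad c=\Om_*+\ell^2\la .
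\end{equation}
We divide $s,e$ by $\ell^2$ and $a,P,Q,Z$ by $\ell^4$, and keep their names. The dot is unaffected by a dilation of $r$. Equation \eqref{eq:sys} and the formulas for $P$ and $Q$ in \eqref{eq:PQ} are unchanged, but now
\begin{equation}\label{eq:scaled}
\begin{gathered}
s=\la+U,\qquad U=U_\ell(x)-H(x/\eps),\qquad U_\ell(x)=\ell^{-2}\big(\Om_*-\Om_0(\ell x)\big),\\
d=1+\ka^2\ell^4x^2,\qquad e=\frac{\dot U}d+\frac{2\ka^2\ell^2x^2\Om}{d^2},\qquad a=\frac{2\ka^2x^2\Om W}d,
\end{gathered}
\end{equation}
where $\Om=\Om_*-\ell^2U$ and $W=2\Om-\ell^2\dot U$. We treat two limits at once.

\begin{itemize}
\item[\bf(I)] $\ell=1$ and $\eps\to0$. This is the setting of Theorem \ref{thm:main}.
\item[\bf(II)] $\ell\to0$ and $\eps\to0$, independently of each other. Here we assume $W_0''(0)<0$.
\end{itemize}

In either limit the coefficients converge locally uniformly on $0<x<\infty$. The limiting equation will be called the \emph{outer system}. It is given by \eqref{eq:scaled} with $\ell=1$ and $U=U_1$ in case (I), and with $\ell=0$ and $U=\frac18|W_0''(0)|x^2$ in case (II). It does not depend on $h$.

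On any real interval where $s\ne0$, solutions of \eqref{eq:sys} satisfy $(Z\bar X)\dot{}=P|\dot X|^2+Q|X|^2$. The real and imaginary parts of this identity are
\begin{align}
\Re(Z\bar X)\dot{}&=E, & E&:=\Re P\,|\dot X|^2+\Re Q\,|X|^2,\label{eq:E}\\
\Im(Z\bar X)\dot{}&=(\Im\la)\,w, & w&:=2\Re s\,\big(|\dot X|^2/d+m^2|X|^2\big)+2e|X|^2.\label{eq:w}
\end{align}
For a nonzero solution, $w>0$ wherever $\Re s>0$. This is the complex form of the monotonicity of the flow \eqref{eq:flow}.

\subsection{The two ends of the cylinder}

For $s_0\in\C\setminus\{0\}$, the matrix
\[
M(s_0)=\begin{pmatrix}0&s_0^{-2}\\ m^2s_0^2&0\end{pmatrix}
\]
has eigenvalues $\pm m$. Let $\Pi$ be the spectral projection for $+m$. Its range is spanned by $(1,ms_0^2)$. The following facts are standard.

\begin{lem}\label{lem:volt}
Let $\dot V=(M(s_0)+B(\tau))V$, and put $\tilde V=e^{-m\tau}V$.
\begin{itemize}
\item[\rm(i)] If $\tau_1\le\tau_2$ and $b=\int_{\tau_1}^{\tau_2}|B|\,d\tau$, then
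\[
|\tilde V(\tau_2)-\Pi\tilde V(\tau_1)|\le C\big(b+e^{-2m(\tau_2-\tau_1)}\big)|\tilde V(\tau_1)| .
\]
The constant is uniform as long as $b$, $s_0$, and $1/s_0$ are bounded.
\item[\rm(ii)] If $B$ is integrable at $-\infty$, exactly one solution has $\tilde V(-\infty)=(1,ms_0^2)$. We call it the \emph{regular} solution. The function $\tilde V\in L^\infty(-\infty,\tau_0)$ depends holomorphically on $s_0$ and on $B\in L^1(-\infty,\tau_0)$.
\item[\rm(iii)] If $B$ is integrable at $+\infty$, then $\tilde V(+\infty)=A\cdot(1,ms_0^2)$, where $A$ is a nonzero linear functional on the space of solutions.
\end{itemize}
\end{lem}

\begin{proof}
The propagator $e^{\tau(M-m)}=\Pi+e^{-2m\tau}(1-\Pi)$ is bounded for $\tau\ge0$. Duhamel's formula and Gr\"onwall's inequality give (i). Duhamel's formula started at $-\infty$ is a Volterra equation, whose Neumann series gives (ii). For (iii), let $\tau_2\to\infty$ and then $\tau_1\to\infty$ in (i). This shows that the limit exists and lies in the range of $\Pi$. It is not zero if $0\neq\tilde V(\tau_1)=\Pi\tilde V(\tau_1)$ and $\tau_1$ is large.
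\end{proof}

Near $x=0$ the outer system has this form, with $s_0=\la$ and $B=O(x^2)$. We write $V^-$ for its regular solution, so that $X^-\sim x^m$.

At the other end we use a barrier. Let $D$ be a closed disc, centered on the real axis, inside the sector $|\Im\la|<\frac12\Re\la$.

\begin{prop}\label{prop:far}
There is an $R\ge1$ such that the following holds for all $\la\in D$, both for the outer system and for all $(\ell,\eps)$ close to the limit.
\begin{itemize}
\item[\rm(i)] On $x\ge R$ we have $E\ge\frac25|s|^2(|\dot X|^2/d+|X|^2)$ and $0\le w\le CE$.
\item[\rm(ii)] A solution has $\int_{x\ge R}E\,d\tau<\infty$ if and only if $\Re(Z\bar X)\le0$ on $[R,\infty)$. In that case $Z\bar X\to0$ as $x\to\infty$.
\item[\rm(iii)] These solutions are the multiples of a single solution $V^+$ with $X^+(R)=1$. It is holomorphic in $\la$ and real for real $\la$.
\item[\rm(iv)] In the limit, $V^+(R)$ converges to its value for the outer system, uniformly on $D$.
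\end{itemize}
\end{prop}

\begin{proof}
We first choose $R$ so that
\begin{equation}\label{eq:tail}
U\ge0\quad\text{and}\quad a\le\tfrac15|s|^2\qquad\text{for }x\ge R .
\end{equation}
The bound $W\le2\Om\le C/(1+r^2)$ is uniform in $\ell,\eps\le1$. In case (I) it gives $U\to\Om_*$ and $a\le2\Om W\to0$ as $x\to\infty$, uniformly in $\eps$, and \eqref{eq:tail} follows. In case (II) put $n(x)=\min(x^2,\ell^{-2})$, with $n=x^2$ for the outer system. The same bound gives $a\le Cn$. Since $W_0''(0)<0$, we have $\Om_*-\Om_0(r)\ge\min(r^2,1)/C$. Also $H(x/\eps)=O(\eps^2)$ for $x\ge1$. Hence $|s|\ge U\ge n/C$ for $x\geq1$, and \eqref{eq:tail} holds once $R$ and $1/\ell$ are large.

For $x\ge R$ the number $s=\la+U$ lies in the sector, so $\Re s^2\ge\frac35|s|^2$. Therefore
\[
\Re P\ge\tfrac35|P|,\qquad \Re Q\ge\tfrac25|s|^2+2e\Re s,\qquad |Q|\le C\Re Q .
\]
As $\Re s\ge\min_D\Re\la>0$, this proves (i).

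If $\Re(Z\bar X)\le0$ on $[R,\infty)$, then $E$ is integrable by \eqref{eq:E}. Conversely, let $E$ be integrable. Both $|(Z\bar X)\dot{}\,|$ and $|Z\bar X|=|s|^2|\dot X||X|/d$ are at most $CE$, because $d\ge1$. Hence $Z\bar X\to0$, and $\Re(Z\bar X)\le0$ by \eqref{eq:E}. This proves (ii).

By (ii), a solution with integrable $E$ and $X(R)=0$ has $\int E\,d\tau=0$ and therefore vanishes. On the Hilbert space of functions with $\int_{x\ge R}E\,d\tau<\infty$, the form $\int_{x\ge R}(P\dot X_1\dot{\bar X}_2+QX_1\bar X_2)\,d\tau$ is bounded and coercive. It is a polynomial in $\la$, and the space does not depend on $\la\in D$. So the Lax--Milgram lemma provides a solution with $X(R)=1$ that is holomorphic in $\la$. By uniqueness it is real for real $\la$. This proves (iii).

For (iv), take parameters tending to the limit, and $\la_j\to\la$ in $D$. Normalize the corresponding vectors $V^+(R)$ to length one. Along a subsequence the solutions converge, locally uniformly, to a nonzero solution of the outer system. It inherits the inequality $\Re(Z\bar X)\le0$, so by (ii) and (iii) it is a multiple of the outer $V^+$. Dividing by $X(R)$ gives the claim.
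\end{proof}

\subsection{Obtaining connectors for the outer system}

Let $\la>0$, and let $\Theta^\pm$ be the Pr\"ufer angles of the solutions $V^\pm$ of the outer system. By \eqref{eq:E}, $X^+Z^+$ increases strictly to $0$ for large $x$. We can therefore lift the angles to $\R$ so that $\Theta^-(0)\in(0,\pi)$, and $\Theta^+(x)\in(-\pi,0)$ for large $x$. These lifts are continuous in $\la$. Put
\[
\varphi(\la)=\Theta^-(1)-\Theta^+(1),\qquad F(\la)=X^-Z^+-Z^-X^+ .
\]
The Wronskian $F$ does not depend on $x$, and it is a nonzero multiple of $\sin(\varphi/2)$. On the lines $\Theta\in2\pi\Z$ we have $\dot\Theta=2/P>0$, so they are crossed only upwards. It follows that there is a connector with winding number $N$ if and only if $\varphi(\la)=2\pi(N+1)$.

\begin{prop}\label{prop:kelvin}
For each $N\ge0$ there is exactly one $\la_N>0$ with $\varphi(\la_N)=2\pi(N+1)$. It is a simple zero of $F$, and the $\la_N$ decrease strictly to $0$.
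\end{prop}

\begin{proof}
For a holomorphic family of solutions that is real for real $\la$,
\[
\tfrac12\rho^2\,\partial_\la\Theta=Z\,\partial_\la X-X\,\partial_\la Z=-\lim_{\Im\la\to0}\frac{\Im(Z\bar X)}{\Im\la}.
\]
By \eqref{eq:w}, the quotient on the right, taken at $x=1$, equals $\int_{x\le1}w\,d\tau$ for $V^-$ and $-\int_{x\ge1}w\,d\tau$ for $V^+$. By Fatou's lemma $\partial_\la\Theta^-(1)<0<\partial_\la\Theta^+(1)$. Thus $\varphi'<0$.

In both outer systems $a\le C(1+U)$. So for large $\la$ we have $Q>0$ everywhere, and $XZ$ is strictly increasing. Then $X^-Z^->0>X^+Z^+$ for all $x$. Hence $\Theta^-$ is confined to $(0,\pi)$ and $\Theta^+$ to $(-\pi,0)$, which gives $\varphi<2\pi$.

Now let $\la$ be small. On the interval $\sqrt\la\le x\le2\sqrt\la$, whose length in $\tau$ is $\ln2$, we have $s=O(\la)$, $e=O(\la)$, and $a\ge\ka^2\Om_*^2\la$. So $P\le C\la^2$ and $Q\le-\la/C$ there. By Sturm's comparison theorem, the number of zeros of $X^-$ in this interval tends to infinity as $\la\to0$. Hence $\Theta^-(1)\to\infty$. On the other hand $\Theta^+(1)<0$, since $\Theta^+$ cannot cross $0$ downwards. Therefore $\varphi\to\infty$ as $\la\to0$, and the proposition follows from the intermediate value theorem.
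\end{proof}

In case (I) this proves Theorem \ref{thm:main}(a), with $c_N=\Om_*+\la_N$.

\subsection{The core system}

For the rest of this section we fix $N$ and assume that $h$ satisfies the hypotheses of Theorem \ref{thm:main}(b), with $H(y_c)=\la_N$. Since $h'(y_c)<0$, formula \eqref{eq:Om} gives $H'(y_c)<0$. As $H$ is nonincreasing, $y_c$ is the only real solution of $H=\la_N$. Put
\[
\mu:=h'(y_c)/H'(y_c)>0 .
\]

We now use the variable $y=x/\eps$, in which $s=\la-H(y)+U_\ell(\eps y)$. Setting $\eps=0$ at fixed $y$ gives the \emph{core system}
\begin{equation}\label{eq:core}
P=s^2,\qquad Q=m^2s^2+2s\dot s,\qquad s=\la-H(y).
\end{equation}
It is singular at the critical layer $s=0$. Note that $\ddot s+2\dot s=-\dot h$, because $h=2H+\dot H$.

Choose a small closed disc $\Delta\subset\C$ centered at $y_c$, on which $h$ and $H$ are holomorphic and $\Re H'<0$. Let $Y>y_c$ be its right endpoint. Let $\Gamma$ be the path that runs from $0$ to $\Delta$ along the real axis, and then to $Y$ along the \emph{upper} half of $\partial\Delta$. As $H$ is injective on $\Delta$, we have $H\ne\la_N$ on $\Gamma$. We take the disc $D$ centered at $\la_N$, and so small that for $\la\in D$
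\[
H\neq\la\ \text{ on }\Gamma,\qquad \Re\la>H(Y).
\]

Since $W_0$ is analytic near the axis, the coefficients \eqref{eq:scaled} are holomorphic in $y\in\Delta$ when $\eps$ is small. On $\Gamma$, the functions $P$ and $Q$ differ from \eqref{eq:core} by $O(\eps^2|y|^2)$, uniformly in $\ell$. Let $V^c_\eps(y)$ be the regular solution, normalized by $X\sim y^m$, continued along $\Gamma$ and then along $[Y,\infty)$. We suppress its dependence on $\ell$. By Lemma \ref{lem:volt}(ii) it is holomorphic in $\la\in D$, and
\begin{equation}\label{eq:coreconv}
V^c_\eps=V^c_0+O(\eps^2|y|^m)\qquad\text{for bounded } y,
\end{equation}
where $V_0^c$ is the corresponding solution of the core system.

\begin{lem}\label{lem:contour}
If $\eps$ is small and $\Im\la>0$, then on $[Y,\infty)$ the solution $V^c_\eps$ agrees with the regular solution continued along the real axis.
\end{lem}

\begin{proof}
The function $U_\ell(\eps y)-H(y)$ is real for real $y$, and its derivative has positive real part on $\Delta$. Its imaginary part is therefore nonnegative on the upper half of $\Delta$. Thus $\Im s\ge\Im\la>0$ there, and the system has no singular point between the two paths.
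\end{proof}

\subsection{The flux through the critical layer}

Define
\[
f_\eps(\la)=-\Im\big(Z^c_\eps\,\overline{X^c_\eps}\big)(Y).
\]
We determine its sign for real $\la$. We shall use that, in terms of $\xi=X/y$, the system \eqref{eq:sys} reads
\begin{equation}\label{eq:xi}
(y^2P\dot\xi)\dot{}=y^2q\,\xi,\qquad q:=Q-P-\dot P .
\end{equation}
For the core system, $q=(m^2-1)s^2$.

\begin{prop}\label{prop:flux}
There is an $f_*>0$ such that, in either limit and for real $\la\to\la_N$,
\[
f_\eps(\la)=f_*+o(1)\quad\text{if }m\ge2,\qquad\qquad f_\eps(\la)=\eps^4\big(f_*+o(1)\big)\quad\text{if }m=1 .
\]
\end{prop}

\begin{proof}
\emph{The case $m\ge2$.} By \eqref{eq:coreconv} it suffices to show that $f_0(\la_N)>0$. For the core system, $\psi=sX$ satisfies Rayleigh's equation
\[
\ddot\psi=\big(m^2-\dot h/s\big)\psi .
\]
At $\tau_c=\ln y_c$ the coefficient has a simple pole with residue $\mu$. By the method of Frobenius, there are constants $\psi_c$ and $C_1$ such that, as $\tau\to\tau_c$ in the closed upper half plane,
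\[
\psi=\psi_c+O\big(|(\tau-\tau_c)\ln(\tau-\tau_c)|\big),\qquad \dot\psi=\mu\psi_c\ln(\tau-\tau_c)+C_1+o(1).
\]
On the real axis $\Im(Z\bar X)=\Im(\dot\psi\bar\psi)$. This quantity is constant on each side of $\tau_c$. It vanishes on the left, where the solution is real. The argument of $\tau-\tau_c$ drops from $\pi$ to $0$ as we pass above $\tau_c$. Hence
\[
f_*:=f_0(\la_N)=\pi\mu|\psi_c|^2 .
\]
It remains to see that $\psi_c\ne0$. We have $\xi\sim y^{m-1}$ and $y^2s^2\dot\xi\to0$ as $y\to0$, and $q>0$ on $(0,y_c)$. By \eqref{eq:xi}, both $\xi$ and $y^2s^2\dot\xi$ are then positive and increasing on $(0,y_c)$. Thus $\dot\xi\ge(\tau_c-\tau)^{-2}/C$ near $\tau_c$. Integrating, we find that $|\psi|=y|s|\xi$ stays away from zero as $\tau\uparrow\tau_c$.

\smallskip
\emph{The case $m=1$.} Now $X^c_0=y$, which carries no flux, so we must expand further. From \eqref{eq:scaled},
\[
q=\ka^2x^2\Big[\ell^4s^2\Big(\frac1d+\frac2{d^2}\Big)+\frac{4\ell^2\Om s}{d^2}-\frac{2\Om W}d\Big]=-\eps^2\ka^2y^2g(y)+O(\eps^4|y|^4),
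\]
where
\[
g=2(\Om_*+\ell^2H)(2\Om_*+\ell^2h)+\ell^2(H-\la)\big(4\Om_*+\ell^2(3\la+H)\big).
\]
By \eqref{eq:coreconv}, $\xi=1+O(\eps^2)$ on $\Gamma$. Integrating \eqref{eq:xi}, we see that $S:=y^2P\dot\xi/\xi$ satisfies
\[
S=-\eps^2G+O(\eps^4|y|^4),\qquad G(y):=\ka^2\int_0^yg(y')\,y'^3\,dy' .
\]
It also solves the Riccati equation $\dot S=y^2q-S^2/(y^2P)$, which we integrate along $\Gamma$. For real $\la$ the integral of $y^2q$ is real, since $q$ is holomorphic on $\Delta$. If a function is real on the real axis and has a single pole there, its integral along a path passing above the pole has imaginary part $-\pi$ times the residue. Therefore
\[
\Im S(Y)=\pi\eps^4\operatorname*{Res}_{s=0}\frac{G^2\,d\tau}{y^2s^2}+O(\eps^6)
=\pi\eps^4\,\frac{G^2}{y^2\dot s^2}\Big(\frac{2\dot G}G-2-\frac{\ddot s}{\dot s}\Big)\Big|_{s=0}+O(\eps^6),
\]
with $s=\la-H$, uniformly in $\ell$ and in real $\la$ near $\la_N$. Moreover $Z/X=P+S/y^2$, so that $f_\eps=-|\xi(Y)|^2\Im S(Y)$. At $\la=\la_N$ we have $2+\ddot s/\dot s=\mu$ at the critical layer. This gives the stated expansion, with
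\[
f_*=\frac{\pi G^2}{y^2\dot s^2}\Big(\mu-\frac{2\dot G}G\Big)\Big|_{y=y_c},
\]
where $\ell=1$ in case (I) and $\ell=0$ in case (II). On $(0,y_c)$ we have $H\ge\la_N$ and $h\ge h(y_c)$, hence $g\ge g(y_c)>0$. It follows that $G(y_c)\ge\frac14\ka^2g(y_c)y_c^4=\frac14\dot G(y_c)>0$. Since $\mu>8$ by hypothesis, $f_*>0$.
\end{proof}

\subsection{Joining the core and outer systems}

As $y\to\infty$ we have $H,\dot H=O(y^{-2})$. So Lemma \ref{lem:volt}(iii) applies to the core system with $s_0=\la$, and
\[
y^{-m}V^c_0(y)\to A(\la)\,(1,m\la^2)
\]
for some holomorphic function $A$. We claim that $A(\la_N)\ne0$. If $m=1$, then $A=1$. If $m\ge2$, note that for $\la=\la_N$ the system on $[Y,\infty)$ is real. The kernel of the functional in Lemma \ref{lem:volt}(iii) is then spanned by a real solution, and $\Im(Z\bar X)=0$ for all its multiples. Since $f_0(\la_N)\neq0$, the solution $V_0^c$ is not among them.

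Put $V_\eps(x)=\eps^mV^c_\eps(x/\eps)$ for $x\ge\eps Y$. In this range
\begin{equation}\label{eq:spos}
\Re s\ge\Re\la-H(Y)>0 .
\end{equation}

\begin{prop}\label{prop:match}
We have $|V_\eps(x)|\le Cx^m$ for $\eps Y\le x\le R$ and $\la\in D$. In either limit $V_\eps\to A(\la)V^-$, locally uniformly for $x>0$ and $\la$ in the interior of $D$.
\end{prop}

\begin{proof}
By \eqref{eq:scaled} and \eqref{eq:spos}, the matrix of the system on $[\eps Y,R]$ is $M(\la)+B$ with $|B|\le C(x^2+\eps^2/x^2)$. Thus $\int|B|\,d\tau$ is bounded. Since $x^{-m}V_\eps(x)=y^{-m}V_\eps^c(y)$, the bound on $V_\eps$ follows from Lemma \ref{lem:volt}(i). The same lemma gives, for $y_1\ge Y$ and $\eps y_1\le x\le R$,
\[
\big|x^{-m}V_\eps(x)-\Pi\,y_1^{-m}V^c_\eps(y_1)\big|\le C\big(x^2+y_1^{-2}+(\eps y_1/x)^{2m}\big).
\]
Fix $\la$, and let $V$ be a limit of $V_\eps$ along a subsequence. It solves the outer system. Pass to the limit in the last inequality using \eqref{eq:coreconv}, and then let $y_1\to\infty$. The result is $x^{-m}V(x)=A(\la)(1,m\la^2)+O(x^2)$. Hence $V=A(\la)V^-$ by Lemma \ref{lem:volt}(ii). The uniformity in $\la$ follows from Vitali's theorem.
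\end{proof}

\begin{thm}\label{thm:join}
For all $(\ell,\eps)$ close enough to the limit {\rm(I)} or {\rm(II)}, the vortex \eqref{eq:family} has an unstable mode with $c=\Om_*+\ell^2\la_\eps$. Here $\la_\eps\to\la_N$, and
\begin{equation}\label{eq:rate}
\Im\la_\eps=\frac{\eps^{2m}f_\eps(\Re\la_\eps)}{|A(\la_N)|^2K+o(1)},
\end{equation}
where $K\in(0,\infty)$ is the integral $\int_{x>0}w\,d\tau$ for the connector $V^-$ at $\la=\la_N$.
\end{thm}

\begin{proof}
Consider the Wronskian of $V_\eps$ and the solution $V^+$ of the same system. It is holomorphic in $\la$. By Propositions \ref{prop:far}(iv) and \ref{prop:match} it converges locally uniformly to $AF$, which has a simple zero at $\la_N$. By Hurwitz's theorem it has a zero $\la_\eps\to\la_N$. For $\la=\la_\eps$, the solution $V_\eps$ is a multiple of $V^+$.

We integrate \eqref{eq:w} for this solution from $x=\eps Y$ to infinity:
\begin{equation}\label{eq:balance}
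\eps^{2m}f_\eps(\la_\eps)=(\Im\la_\eps)\,I_\eps,\qquad I_\eps:=\int_{x\ge\eps Y}w\,d\tau .
\end{equation}
We claim that $I_\eps\to|A(\la_N)|^2K$. On $[\eps Y,R]$ we have $w\le Cx^{2m}$. So for each $R'\ge R$ the integral over $x\le R'$ converges, by Proposition \ref{prop:match} and dominated convergence. By Proposition \ref{prop:far}, the rest is at most
\[
C\int_{x\ge R'}E\,d\tau=-C\Re(Z_\eps\bar X_\eps)(R').
\]
This converges to $-C|A(\la_N)|^2(Z^-X^-)(R')$, which tends to $0$ as $R'\to\infty$ because $V^-$ is a connector. The claim follows.

The vectors $V^c_\eps(Y)$ are holomorphic in $\la$ and uniformly bounded on $D$. By Cauchy's estimate, $f_\eps(\la_\eps)=f_\eps(\Re\la_\eps)+O(|\Im\la_\eps|)$. Inserting this in \eqref{eq:balance} gives \eqref{eq:rate}.

By Proposition \ref{prop:flux} we conclude that $\Im\la_\eps>0$. Lemma \ref{lem:contour} now allows us to replace $\Gamma$ by the real axis. We obtain a solution on $(0,\infty)$ that is regular at the axis and has integrable $E$ at infinity. It satisfies \eqref{eq:bc}, and so it is an unstable mode.
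\end{proof}

Case (I) of Theorem \ref{thm:join}, together with Proposition \ref{prop:flux}, gives Theorem \ref{thm:main}(b) with
\[
\gamma=\frac{f_*}{|A(\la_N)|^2K}.
\]

\section{Connection with the known stability theorem}

We first state the result of Gallay and Smets \cite{GS1}. Assume:
\begin{itemize}
\item[\bf(H1)] $W$ is a positive $C^1$ function on $[0,\infty)$, with $W'(0)=0$, $W'(r)<0$ for $r>0$, and $\int_0^\infty Wr\,dr<\infty$.
\item[\bf(H2)] $J=\Phi/\Om'^2$ satisfies $J'(r)<0$ for $r>0$, and $rJ'(r)\to0$ as $r\to\infty$.
\end{itemize}
Then for all $m\in\Z$ and $k\neq0$, the linearized Euler operator has purely imaginary spectrum on the space of perturbations with wave numbers $m,k$ and square integrable vorticity. In particular there is no unstable mode.

All our vortices satisfy (H1). For those of Theorem \ref{thm:main}, $J$ is of order $\eps^2$ at the critical layer and of order one at $r=1$, so (H2) fails. Thus (H2) cannot be dropped from the stability theorem. Theorem \ref{thm:dense} identifies the regularity at which the two results meet.

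\begin{proof}[Proof of Theorem \ref{thm:dense}]
We first make $W_0$ analytic near the axis. Being smooth and radial, it has the form $W_0=v(r^2)$ with $v$ smooth on $[0,\infty)$. Here $v'<0$ on $(0,\infty)$ and $v'(0)\le0$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small $\eta>0$, define $\tilde v$ by $\tilde v(\infty)=0$ and
\[
\tilde v'(t)=\big(1-\chi(t/\eta)\big)v'(t)+\chi(t/\eta)\big(v'(0)-\eta\big)<0 .
\]
The difference $\tilde v-v$ is supported in $[0,\eta]$. Its first derivative is $O(\eta)$, and its second is $O(1)$. So $\tilde v(r^2)$ is a monotone vortex within $O(\eta)$ of $W_0$ in $C^2(\R^2)$, and equal to $W_0$ for $r\ge\sqrt\eta$. Near the axis it is a quadratic polynomial with negative second derivative. We may therefore assume that $W_0$ is analytic near the axis and that $W_0''(0)<0$.

Take $\ka=1$, and let $\la_0$ be given by Proposition \ref{prop:kelvin} for the outer system of case (II). Let $h$ be a compactly supported core with $H(y_c)=\la_0$, as in the remark after Theorem \ref{thm:main}. By case (II) of Theorem \ref{thm:join}, we can \emph{fix} $\eps$ so that \eqref{eq:family} is unstable for all small $\ell$, with $k=m\ell$. The perturbation $\ell^2h(r/\eps\ell)$ is supported in $r\le2\eps\ell$, and its $C^\alpha$ norm is $O(\ell^{2-\alpha})$. This proves the first assertion.

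Now let $W_0=2(1+r^2)^{-2}$, so that $\Om_0=(1+r^2)^{-1}$ and $J=1+r^{-2}$. Let $W$ be a monotone vortex such that $W-W_0$ is supported in $r\le1$ and has $C^2$ norm less than $\delta$. Then $W'-W_0'=O(\delta r)$. By \eqref{eq:Om}, also $\Om'-\Om_0'=O(\delta r)$, and for $r\ge1$ the difference $\Om-\Om_0$ equals $r^{-2}$ times a constant of size $O(\delta)$. Hence the ratios
\[
W/W_0,\qquad W'/W_0',\qquad \Om/\Om_0,\qquad \Om'/\Om_0'
\]
are all $1+O(\delta)$ on $(0,\infty)$, and the first two equal $1$ for $r\ge1$. Using $r\Om'=W-2\Om$ and $r\Om''=W'-3\Om'$, we obtain
\[
\frac{rJ'}J=4+\frac W\Om+\frac{rW'}W-\frac{2W'}{\Om'}=\frac{-2+O(\delta)}{1+r^2},\qquad J=(1+r^{-2})(1+O(\delta)).
\]
So (H1) and (H2) hold for small $\delta$, and $W$ has no unstable mode.
\end{proof}

\section{Nonlinear instability}

We follow Grenier's scheme \cite{Gre}; see \cite{AO} for nonlinear instability of vortices with axial flow. Let $\mathbb P$ be the Leray projection, and let $Lu=-\mathbb P(\bar u\cdot\nabla u+u\cdot\nabla\bar u)$. For $j\in\Z$, the $j$-th \emph{sector} consists of the divergence free fields with wave numbers $(jm,jk)$. Let $\Lambda$ be the supremum of the growth rates of all unstable modes in the sectors $j\ge1$. It is positive by hypothesis, and the energy identity gives $\Lambda\le\|\nabla\bar u\|_{L^\infty}$.

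\begin{lem}\label{lem:group}
Let $\Lambda'>\Lambda$, $n\ge1$, and $j\in\Z$. Then $\|e^{tL}u\|_{H^n}\le Ce^{\Lambda't}\|u\|_{H^n}$ for $t\ge0$ and all $u$ in the $j$-th sector, with $C=C(\Lambda',n,j)$.
\end{lem}

\begin{proof}
If $j=0$, then $u_r=0$ and $Lu=\mathbb P(2\Om u_\theta e_r)=0$. By conjugation we may now assume $j\ge1$. Since $jk\ne0$, the norm $\|u\|_{H^n}$ is equivalent to $\|\zeta\|_{H^{n-1}}$, where $\zeta=\operatorname{curl}u$. As in \eqref{eq:vort}, $\partial_t\zeta=(L_0+L_1)\zeta$, with
\[
L_0\zeta=(-ijm\Om+\mathcal N)\zeta,\qquad L_1\zeta=ijkWu-(u\cdot\nabla W)e_z,\qquad u=\operatorname{curl}(-\Delta)^{-1}\zeta .
\]
Let these operators act on all $H^{n-1}$ fields with wave numbers $(jm,jk)$, divergence free or not. The operator $L_0$ is bounded, and its spectrum is imaginary because $\mathcal N^2=0$. The operator $L_1$ is compact. Indeed, $u$ gains a derivative, and $W$ tends to zero at infinity together with all its derivatives, by interpolation.

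By the Fredholm alternative, every point $\sigma$ of the spectrum of $L_0+L_1$ with $\Re\sigma>0$ is an eigenvalue. Taking the divergence of the eigenvalue equation gives $(\sigma+ijm\Om)\operatorname{div}\zeta=0$. So the eigenfunction is divergence free and is the curl of an unstable mode. Hence $\Re\sigma\le\Lambda$. As $L_0+L_1$ is bounded, the claim follows from the spectral mapping theorem and the spectral radius formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlin}]
Choose an unstable mode in one of the sectors, with growth rate $\nu>\Lambda/2$, and let $u_1(t)$ be its real part. It lies in every $H^n$. Its axial wave number is not zero, so we can normalize it by $\|u_1(t)\|_{L^2}=e^{\nu t}$. For $j\ge2$ define
\[
u_j(t)=-\int_0^te^{(t-t')L}\,\mathbb P\sum_{i=1}^{j-1}(u_i\cdot\nabla u_{j-i})(t')\,dt' .
\]
Each $u_j$ lies in a finite sum of sectors. Lemma \ref{lem:group} with $\Lambda'<2\nu$ gives, by induction, $\|u_j(t)\|_{H^n}\le C_{j,n}e^{j\nu t}$ for all $n$.

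Let $\delta_1>0$ be small, and put $\beta(t)=\delta_1e^{\nu t}$ and $u^{\rm app}=\sum_{j=1}^{j_0}\delta_1^ju_j$. As long as $\beta\le1$, the field $\bar u+u^{\rm app}$ solves the Euler equations up to an error whose $H^3$ norm is at most $C\beta^{j_0+1}$. Let $\bar u+u^{\rm app}+v$ be the exact solution with $v(0)=0$. By the standard energy method \cite[Chapter 3]{MB}, it exists and is smooth for as long as $\|v\|_{H^3}$ stays bounded, and
\[
\frac d{dt}\|v\|_{H^3}\le C_0\big(1+\|u^{\rm app}\|_{H^4}+\|v\|_{H^3}\big)\|v\|_{H^3}+C\beta^{j_0+1}.
\]
Here $C_0$ depends only on $\bar u$ and $k$. Fix $j_0$ with $(j_0+1)\nu>3C_0$. While $\|u^{\rm app}\|_{H^4}$ and $\|v\|_{H^3}$ are at most $1$, Gr\"onwall's inequality gives $\|v\|_{H^3}\le C\beta^{j_0+1}$. By continuity these bounds persist until the time $T$ at which $\beta(T)=\beta_0$, where $\beta_0$ is a small constant independent of $\delta_1$. Then
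\[
\|(u^{\rm app}+v)(T)\|_{L^2}\ge\beta_0-C\beta_0^2\ge\beta_0/2=:\eta .
\]
The initial perturbation $\delta_1u_1(0)$ is as small as we please in $H^n$.
\end{proof}

\section{Summary and Outlook}

We have shown that Rayleigh's two criteria together do not imply the stability of a columnar vortex in three dimensions. The fast Kelvin waves of a monotone vortex are connectors of a flow on a cylinder, one for each winding number. If the vortex is analytic near its axis, each of them is turned into a growing mode by a suitable thin core. Unstable monotone vortices are dense in $C^\alpha$ for $\alpha<2$ and not in $C^2$, and their instability persists for the nonlinear equations.

Our growth rates are small, and we have not computed how small $\eps$ has to be in \eqref{eq:gauss}. It would be of interest to find the largest growth rate that a monotone vortex with given $W(0)$ can have, and the Reynolds number above which the effect survives viscosity. Bending modes ($m=1$) were obtained only for cores that are steep at the critical layer. Finally, we have shown that (H2) cannot be omitted, not that it is necessary for stability. A condition that is both necessary and sufficient remains to be found.

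\end{document}
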